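# Nonreversible reflecting random walk in fractal planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a centered lattice walk in a bounded simply connected planar domain, with arbitrary uniformly elliptic jump rates of bounded range near the boundary. We show that, up to a time change, its possible scaling limits are exactly the obliquely reflected Brownian motions with angle of reflection bounded away from $\pm\pi/2$. The angle is a harmonic average of a local function of the rates. In the von Koch snowflake, every translation invariant boundary rule, deterministic or i.i.d., produces a constant angle.

## 1. Introduction

Burdzy and Chen [4] proved that simple random walk on the lattice cubes inside any bounded domain converges to normally reflected Brownian motion; see also [3]. Chen and Li [7] recently extended this to general symmetric Markov chains. These proofs depend on reversibility, which is easily lost. It fails for a centered walk with nonsymmetric steps, and for simple random walk after a generic change of the rates at the boundary.

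In this paper we remove reversibility in every bounded simply connected planar domain $D$. Our walk has centered steps inside $D$. Within a bounded lattice distance of the boundary its rates are arbitrary, subject to uniform ellipticity and bounded range. We prove the following.

- After a time change, every subsequential limit is an obliquely reflected Brownian motion (Theorem 3.1), and every angle function bounded away from $\pm\pi/2$ occurs (Theorem 5.1). If the stationary distributions lose no mass to the boundary, no time change is needed and the convergence holds in path space.
- Up to a small error that does not depend on the domain, the angle is a harmonic average of quantities computed in finite boxes (Theorem 4.1).
- If the boundary rule is translation invariant, deterministic or i.i.d., the full sequence converges almost surely in two classes of domains. In rectifiable domains in generic position the angle is a function of the normal (Theorem 5.3). In the von Koch snowflake it is a constant (Theorem 5.4).

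The difficulty is that the stationary measure $h$ of the walk is unknown, and may grow exponentially along a thin crevice. The basic estimate is Theorem 2.1. It says that the stream function $\mu$ of the stationary current satisfies $|\mu|\le Ch$, whatever the domain. This gives a sector condition. It also confines the almost analytic function $h-i\mu$ to a sector of opening less than $\pi$. The Schwarz lemma then limits the growth of $h$ just enough for the boundary layer to carry no energy.

Invariance principles with oblique reflection are known in smooth domains [18], piecewise smooth domains [13] and wedges [9, 12], where the direction of reflection can be read off from the boundary steps. Periodic oblique boundary conditions for elliptic equations were homogenized in [2, 8]. Obliquely reflected Brownian motion in general simply connected domains was constructed by Burdzy, Chen, Marshall and Ramanan [5]. Its description by an analytic function comes from [5, 11], and we now recall it in the form that we need.

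Identify $\mathbb R^2$ with $\mathbb C$ and write $a\times b=\operatorname{Im}(\bar ab)$. Fix $x_0\in D$ and let $\phi:D\to\mathbb D$ be conformal with $\phi(x_0)=0$ and $\phi'(x_0)>0$. Let $\Theta$ be the set of harmonic functions $\theta$ on $D$ with $\sup|\theta|<\pi/2$. For $\theta\in\Theta$, let $H=h-i\mu$ be the analytic function with $\arg H=-\theta$ and $h(x_0)=1$. Set
$$
\mathcal E(u,v)=\frac12\int_D\big(h\,\nabla u\cdot\nabla v+\mu\,\nabla u\times\nabla v\big)\,dx. \tag{1.1}
$$
Let $g>0$ be continuous on $D$ and such that $m=gh\,dx$ is finite, and put
$$
\mathcal F=\Big\{u\in W^{1,2}_{\rm loc}(D)\cap L^2(m):\int_D h|\nabla u|^2<\infty\Big\}.
$$
Since $|\mu|\le Ch$, the pair $(\mathcal E,\mathcal F)$ is a nonsymmetric Dirichlet form on $L^2(m)$. Its semigroup $P_t$ is conservative and preserves $m$.

By the Cauchy–Riemann equations, the generator acts as $(2g)^{-1}\Delta$ in $D$. For smooth data, integration by parts gives the boundary condition $\partial_{\mathbf n}u+\tan\theta\,\partial_{\mathbf t}u=0$, where $\mathbf n$ is the inward normal and $\mathbf t=-i\mathbf n$. We call the Markov process with semigroup $P_t$ *obliquely reflected Brownian motion (ORBM) with angle $\theta$ and clock $g$*. When no clock is mentioned, $g=1$. Remark 3.2 compares this definition with that of [5].

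Several of our tools are borrowed. Stream functions and sector conditions are standard in homogenization [14]. Jumps are routed along lattice paths as in [19], and limits are identified through resolvents as in [7]. The logarithmic energy estimate in Section 4 follows Moser [16]. The classical facts about conformal maps and harmonic measure that we use can be found in [10]. The method is two-dimensional, and we make no claim about higher dimensions.

Section 2 contains the estimates for the discrete energy form. The invariance principle is proved in Section 3, and the local formula for the angle in Section 4. Section 5 applies that formula to specific rules and domains.

## 2. Energy form estimates

Let $\Lambda=\mathbb Ze_1+\mathbb Ze_2$ with $e_1\times e_2=1$. Its *cells* are the parallelograms $Q_x=x+[0,1]e_1+[0,1]e_2$, $x\in\Lambda$. Fix a finitely supported $p:\Lambda\setminus\{0\}\to[0,\infty)$, positive at $\pm e_1$ and $\pm e_2$, with
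$$
\sum_s p(s)s=0,\qquad \sum_s p(s)ss^{\mathsf T}=\mathrm{Id}.
$$
The normalizations of area and covariance can always be arranged by linear changes of space and time.

A *lattice domain* $U$ is the inside of a simple closed path made of sides of cells. The corners and sides of the cells in $\overline U$ form a graph with vertex set $V$. Since $\partial U$ is simple, two cells of $U$ with a common corner are linked around that corner by cells of $U$ with common sides. Put $d(z)=\operatorname{dist}(z,\partial U)$. Let $\rho$ be the hyperbolic metric of $U$, whose density lies between $1/(2d)$ and $2/d$.

Fix $K$, large compared with the range of $p$. Jump rates $q:V\times V\to[0,K]$ are called *admissible* if:

1. $q(x,y)\ge1/K$ when $x$ and $y$ are neighbors;
2. $q(x,y)=0$ when the graph distance from $x$ to $y$ exceeds $K$;
3. $q(x,x+\cdot)=p$ when $d(x)>K$.

Constants $c,C$ may change from line to line. In Sections 2 and 4 they depend only on $\Lambda,p,K$ and on any parameters shown as subscripts. In those sections $h,\mu,\theta,H$ and $\mathcal E$ denote the discrete objects defined below.

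Let $h>0$ be a stationary measure for $q$, so that
$$
\sum_y h(y)q(y,x)=h(x)\sum_yq(x,y). \tag{2.1}
$$
By (2.1), the values of $h$ at neighbors are comparable. Let $I_{xy}$ be the unit flow from $x$ to $y$ obtained by averaging over all shortest paths in the graph. By (2.1), the flow
$$
J=\sum_{x,y}h(x)q(x,y)I_{xy}
$$
has no divergence. Hence there is a unique function $\mu$ on cells, zero outside $U$, such that $2J(e)$ is the value of $\mu$ to the left of the oriented edge $e$ minus its value to the right. Write
$$
\mu(x)=\mu(Q_x),\qquad H=h-i\mu,\qquad \theta=\arctan(\mu/h).
$$
We extend functions of $x$ to $U$ by making them constant on the half-open cell $Q_x$.

Where $d\ge C$, equation (2.1) reads $L^*h=0$, with $L^*f(x)=\sum_sp(s)(f(x-s)-f(x))$. The Harnack inequality and difference estimate for centered walks [1, 15] state that a nonnegative solution $f$ in $B(x,2r)$, $r\ge C$, is at most $Cf(x)$ in $B(x,r)$, and that its first differences there are at most $Cf(x)/r$. Applying this again to the differences, after adding a constant, we see that
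$$
\text{the differences of $h$ of order $n=1,2$ are } O(h\,d^{-n})\text{ where } d\ge C. \tag{2.2}
$$
Chaining along hyperbolic geodesics gives
$$
|\log h(z)-\log h(w)|\le C(1+\rho(z,w)),\qquad z,w\in U. \tag{2.3}
$$

The energy form of the walk is
$$
\mathcal E(u,v)=\sum_{x,y}h(x)q(x,y)(u(x)-u(y))v(x).
$$
Extend functions on $V$ linearly along edges, and put
$$
\mathcal E_x(u,v)=h(x)\sum_yq(x,y)\int_{I_{xy}}(v-v(x))\,du-\frac{\mu(x)}2\oint_{\partial Q_x}v\,du .
$$
Let $[u](x)$ be the largest absolute increment of $u$ along an edge within graph distance $K$ of $x$.

**Theorem 2.1.** *For every lattice domain and all admissible rates, $|\mu|\le Ch$. Moreover, $\mathcal E=\sum_x\mathcal E_x$, and*
$$
|\mathcal E_x(u,v)|\le Ch(x)\,[u](x)\,[v](x),\qquad \mathcal E(u,u)\ge c\sum_x h(x)[u](x)^2. \tag{2.4}
$$

*Proof.* *Step* 1. For $\nu=1,2$, let $\partial_\nu f(x)=f(x)-f(x-e_\nu)$ and $j_\nu(z)=\sum_sp(s)I_{0s}(z,z+e_\nu)$, with flows computed in the full lattice. Where $d\ge C$ we have $J(x,x+e_\nu)=(j_\nu*h)(x)$, so
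$$
\partial_2\mu=2j_1*h,\qquad \partial_1\mu=-2j_2*h. \tag{2.5}
$$
Since $I_{0s}$ is a unit flow from $0$ to $s$, we have $L^*f=-j_1*\partial_1f-j_2*\partial_2f$. Therefore
$$
L^*\mu=2\,j_1*j_2*h-2\,j_2*j_1*h=0
$$
on $\{d> C_0\}$, for a suitably large $C_0$.

If $d(x)\le C_0$, a chain of boundedly many cells leads from $Q_x$ to the outside of $U$. Since $|J|\le Ch(x)$ on the edges that it crosses, $|\mu(x)|\le C_1h(x)$. The functions $C_1h\pm\mu$ are thus $L^*$-harmonic on $\{d>C_0\}$ and nonnegative elsewhere. By the maximum principle they are nonnegative everywhere.

*Step* 2. The definition of $\mu$ gives
$$
\sum_{x,y}h(x)q(x,y)\int_{I_{xy}}v\,du=\frac12\sum_x\mu(x)\oint_{\partial Q_x}v\,du .
$$
Hence $\mathcal E=\sum\mathcal E_x$. The integral around $Q_x$ is unchanged if $v$ is replaced by $v-v(x)$, so Step 1 gives the first bound in (2.4). By (2.1), $\mathcal E(u,u)=\frac12\sum h(x)q(x,y)(u(x)-u(y))^2$, which gives the second. ∎

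In particular, $|\theta|\le\theta_0$ for a constant $\theta_0<\pi/2$, and $|H|$ is comparable to $h$.

**Lemma 2.2.** (i) *If $d(z)\ge C_r$, there is an analytic function $F$ on the hyperbolic ball with center $z$ and radius $r$ such that $|\log H-F|\le C_r/d(z)$ on that ball.*

(ii) *Suppose that $|\theta-\beta|\le b$ on $\{d\ge y\}$, where $y\ge1$, and let $\alpha>2b/\pi$. There is $R=R(\alpha,b)\geq 1$ such that*
$$
|\log h(z)-\log h(w)|\le C+\alpha (L+1)
$$
*whenever $z$ and $w$ are joined in $\{d\ge Ry\}$ by a curve of hyperbolic length $L$.*

*Proof.* (i) Write $s=s^1e_1+s^2e_2$. The family of shortest paths from $0$ to $s$ is symmetric about $s/2$. Hence
$$
\sum_zj_\nu(z)=0,\qquad \sum_zj_\nu(z)z=\frac12\sum_sp(s)s^\nu s .
$$
For affine $h$ this gives $2j_\nu*h=-(\nabla h)^\nu$. Then (2.5) becomes $\nabla\mu=-i\nabla h$, which is the Cauchy–Riemann equation for $H$. By (2.2), the bilinear interpolation $\widetilde H$ of $H$ therefore satisfies
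$$
|\bar\partial\log\widetilde H|\le Cd^{-2},\qquad |\log\widetilde H-\log H|\le C/d
$$
where $d\ge C$. On the ball, $d$ is comparable to $d(z)$, and the Euclidean diameter of the ball is at most $C_rd(z)$. We obtain $F$ by subtracting from $\log\widetilde H$ the Cauchy transform of $\bar\partial\log\widetilde H$ over the ball.

(ii) Let $d(z)\ge Ry$ and take $F$ from (i). For large $R$, the values of $F$ lie in a horizontal strip of width $2b+C_r/R$. By the Schwarz lemma, $\operatorname{Re}F$ is Lipschitz with constant $(2b+C_r/R)/\pi$ in the hyperbolic metric of the ball. Within distance one of $z$, the ratio of that metric to $\rho$ tends to one as $r\to\infty$. Choosing first $r$ and then $R$ large, we get $\big|\log|H(z)|-\log|H(w)|\big|\le\alpha$ for $\rho(z,w)\le1$. Now divide the curve into $\lceil L\rceil$ pieces. ∎

From now on we fix $\alpha<1$ and $R$ as in (ii), with $\beta=0$, $b=\theta_0$ and $y=1$.

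A *fan* with base $o\in U$ is one of the following families of unit speed hyperbolic rays $\gamma_t:[0,\infty)\to U$:

- the rays from $o$ in the directions $t\in\mathbb R/2\pi\mathbb Z$, with the first unit of length deleted;
- the rays leaving one side of a geodesic segment at right angles, where the segment has length one and starts at $o$, and $t$ is arclength on it.

In both cases, hyperbolic trigonometry gives
$$
|t-t'|\le Ce^{-s}\sinh\rho(\gamma_t(s),\gamma_{t'}(s')). \tag{2.6}
$$
We stop each ray at $s_t=\inf\{s:d(\gamma_t(s))\le R\}$. This keeps it out of thin crevices.

For $\Gamma\subset\overline U$, let $N_M(\Gamma)$ be the set of vertices within graph distance $M$ of a corner of a cell of $U$ that meets $\Gamma$. Put
$$
\Sigma_t^n=N_M\big(\gamma_t([n,n+1]\cap[0,s_t])\big),\qquad \Sigma_t=\bigcup_{n\ge0}\Sigma_t^n,\qquad \kappa(x)=|\{t:x\in\Sigma_t\}|,
$$
and let $\Phi(x)=h(x)/h(o)+h(o)/h(x)$.

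**Lemma 2.3.** *For every fan and all $t$ and $n$,*
$$
\sum_{x\in\Sigma^n_t}\kappa(x)\Phi(x)\le C_Me^{-(1-\alpha)n}. \tag{2.7}
$$
*Consequently, $\sum_x\kappa(x)^2\Phi(x)\le C_M$.*

*Proof.* We may assume that $n\le s_t$. Put $z=\gamma_t(n)$. The set $\Sigma^n_t$ has at most $C_M(1+d(z))$ points. By Lemma 2.2(ii) and (2.3), $\Phi\le C_Me^{\alpha n}$ on it. So it suffices to prove that $\kappa\le C_Me^{-n}/(1+d(z))$ on $\Sigma^n_t$.

If $d(z)<R$, then $n=0$ and the bound is trivial. Otherwise $d(\gamma_t(0))\ge R$. The starting points of the rays are within hyperbolic distance two of each other, so all the stopped rays lie in $\{d\ge c\}$.

Let $x\in\Sigma_t^n\cap\Sigma_{t'}$. Then a point $w$ of the $n$th piece of $\gamma_t$ and a point $w'$ of the stopped ray $\gamma_{t'}$ lie in cells at bounded graph distance. Join $w$ to $w'$ by a segment if $d(z)$ is large, and through the centers of a bounded chain of cells otherwise. This shows that $\rho(w,w')\le C_M/d(z)$. By (2.6), $|t-t'|\le C_Me^{-n}/d(z)$, which proves (2.7).

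The last assertion follows by summing over $n$ and integrating over $t$. ∎

## 3. Invariance principle for nonreversible reflecting random walk

Let $D$ be a bounded simply connected domain and let $\delta_k\to0$. Call a cell of $\delta_k\Lambda$ *good* if it is contained in $D$. Let $D_k$ be the interior of the union of the good cells that can be reached from a cell containing $x_0$ through good cells with common sides. This is the construction of [4], without the margin used there.

A cell outside $D_k$ that shares a side with it meets $D^c$, and no closed curve in $D$ separates $D^c$. So $D_k$ has neither holes nor pinch points, and $U_k=\delta_k^{-1}D_k$ is a lattice domain for large $k$. Every compact subset of $D$ eventually lies in $D_k$. Hence the normalized Riemann maps $\phi_k:D_k\to\mathbb D$ converge to $\phi$ locally uniformly.

Let $q_k$ be admissible rates on $U_k$, with $K$ independent of $k$. We transfer the objects of Section 2 to $D_k$ by scaling, give them the subscript $k$, and normalize by $h_k(x_0)=1$. Given $g_k>0$ on $V_k$, let $X^k$ be the walk on $V_k$ with rates $\delta_k^{-2}q_k(x,y)/g_k(x)$. It has the stationary measure $m_k=\delta_k^2g_kh_k$, and its generator satisfies $-(L_ku,v)_{m_k}=\mathcal E_k(u,v)$.

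**Theorem 3.1.** (i) *Every subsequence of $\{\theta_k\}$ has a further subsequence converging locally uniformly to an element of $\Theta$.*

(ii) *Suppose that $\theta_k\to\theta$ and $g_k\to g$ locally uniformly, with $g$ continuous and positive. Suppose also that the stationary distributions of $X^k$ are tight in the open set $D$. The assumptions other than $\theta_k\to\theta$ then hold automatically for the choice $g_k=1/h_k$. The stationary walks $X^k$ converge in finite-dimensional distributions to stationary ORBM with angle $\theta$ and clock $g$.*

(iii) *If the assumptions of* (ii) *hold with $g_k=1$, the convergence takes place in the Skorokhod space of $\overline D$-valued paths, and the limit is continuous. It also holds for walks started at points $x_k\to x\in D$, with the limit started at $x$.*

*Proof.* *Step* 1. By (2.3) and Theorem 2.1, the functions $\log H_k$ are locally bounded in $D$. Lemma 2.2(i) and Montel's theorem show that they are precompact, with analytic limits. This proves (i).

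It also shows that $\theta_k\to\theta$ implies $H_k\to H$ locally uniformly. If $g_k=1/h_k$, then $g_k\to1/h$ and $m_k$ is uniform on $V_k$, hence tight. Under the assumptions of (ii), the masses of $m_k$ are bounded, $m$ is finite, and $m_k\to m$ weakly.

*Step* 2. We find a dense set of test functions. In this step we work in the disc, by means of $\phi$. The Schwarz lemma, applied to $\log H$, gives
$$
h(se^{it})\le Ch(re^{it})\Big(\frac{1-r}{1-s}\Big)^{\alpha},\qquad r<s<1.
$$
Bounded smooth functions are dense in $\mathcal F$, by truncation and local mollification. For such a function $v$, let $v^r(se^{it})=v((s\wedge r)e^{it})$. Since $\alpha<1$, for $r\ge1/2$ we have
$$
\int_{|w|>r}h|\nabla v^r|^2\le C(1-r)\int_0^{2\pi}(h|\nabla v|^2)(re^{it})\,dt .
$$
The right side tends to zero along some sequence $r\uparrow1$, because $v$ has finite energy. Along that sequence, $v^r\to v$ in $\mathcal F$. So the class $\mathcal C$ of all functions $v^r$ is dense in $\mathcal F$.

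*Step* 3. Let $v=f\circ\phi\in\mathcal C$, where $f(se^{it})=F(t)$ for $s\ge r$. Let $E_N$ be the closed hyperbolic ball in $D$ with center $x_0$ and radius $N+2$. We construct uniformly bounded functions $v_k$ on $V_k$ that eventually equal $f\circ\phi_k$ on each compact set, and such that for large $N$,
$$
\limsup_{k\to\infty}\sum_{x\notin E_N}h_k(x)[v_k](x)^2\le C\|F'\|_\infty^2\,e^{-(1-\alpha)N}. \tag{3.1}
$$

Let $\Gamma_t$ follow the ray $s\mapsto\phi_k^{-1}(se^{it})$ until its distance from $\partial D_k$ is $R\delta_k$, and then go straight to a nearest boundary point, chosen measurably. For $t\ne t'$, the set $\Gamma_t\cup\Gamma_{t'}$ is a cross-cut or a Jordan curve. So it separates the two sectors that it forms at $x_0$. Let $\chi_{t,t'}$ be the indicator of the component of $\overline{D_k}\setminus(\Gamma_t\cup\Gamma_{t'})$ containing the counterclockwise sector from $t$ to $t'$.

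With $\bar F$ denoting the mean of $F$, put
$$
v_k(x)=\bar F+\frac1{2\pi}\iint F'(t)\chi_{t,t'}(x)\,dt'\,dt\qquad\text{if }|\phi_k(x)|>r,
$$
and $v_k=f\circ\phi_k$ elsewhere. On a fixed compact set and for large $k$, $\chi_{t,t'}(x)$ is the indicator that $\arg\phi_k(x)$ lies in the arc $(t,t')$. Integration by parts then shows that the displayed expression equals $F(\arg\phi_k(x))$.

The function $\chi_{t,t'}$ is constant on every edge that misses $\Gamma_t\cup\Gamma_{t'}$. Hence $[v_k]\le2\|F'\|_\infty\kappa$ outside $E_N$, where $\kappa$ belongs to the radial fan at $x_0$ and $M$ is a large constant. For large $k$, the sets $\Sigma^n_t$ with $n<N$ lie in $E_N$. So (3.1) follows from (2.7).

*Step* 4. Write $f_k\to f$ if the $f_k$ are uniformly bounded and converge to $f$ in measure on compact sets. By tightness, this implies convergence of the inner products in $L^2(m_k)$. Let $G^k_\lambda$ and $G_\lambda$ denote the resolvents. Let $f_k\to f$ and put $u_k=G^k_\lambda f_k$.

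Both $\|u_k\|_\infty$ and $\mathcal E_k(u_k,u_k)$ are bounded. By (2.4) and Rellich's theorem, $u_k\to u$ along a subsequence, and the difference quotients converge weakly in $L^2_{\rm loc}(D)$. By lower semicontinuity, $u\in\mathcal F$. We claim that $\mathcal E_k(u_k,v_k)\to\mathcal E(u,v)$ for $v$ and $v_k$ as in Step 3.

By (2.4), (3.1) and the Cauchy–Schwarz inequality, the terms $\mathcal E_{k,x}$ with $x\notin E_N$ contribute arbitrarily little when $N$ is large. On $E_N$, the quantity $\delta_k^{-2}\mathcal E_{k,x}$ is a fixed linear combination of products of three factors: $h_k$ or $\mu_k$, a difference quotient of $u_k$, and a difference quotient of $v_k$. The first and third factors converge boundedly almost everywhere, and the second converges weakly. So the limit can be computed from affine functions. For these, in lattice units, symmetry of the shortest paths and Stokes' theorem give
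$$
\int_{I_{0s}}(v-v(0))\,du=\tfrac12(s\cdot\nabla u)(s\cdot\nabla v),\qquad \oint_{\partial Q_0}v\,du=-\nabla u\times\nabla v .
$$
This yields (1.1) and proves the claim.

Thus $\mathcal E(u,v)+\lambda(u,v)_m=(f,v)_m$ for all $v\in\mathcal C$. By Step 2, $u=G_\lambda f$. Therefore $G_\lambda^kf_k\to G_\lambda f$.

The functions $P^k_tG^k_1f_k=G^k_1P^k_tf_k$ have bounded energy and are uniformly Lipschitz in $t$. They are therefore precompact, and their Laplace transforms identify the limit as $P_tG_1f$. The functions $G_1f$ are dense in $L^2(m)$, and all the semigroups are $L^2$ contractions. Hence $P^k_tf_k\to P_tf$ whenever $f_k\to f$. Iterating this proves (ii).

*Step* 5. Let $g_k=1$ and let $f$ be a coordinate function. The martingale part of $f(X^k)$ has jumps of size $O(\delta_k)$ and a uniformly Lipschitz predictable bracket. It is therefore tight, with continuous limits. It remains to treat $\int_0^tL_kf(X^k_s)\,ds$.

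Choose $\chi\in C_c^\infty(D)$ with $0\le\chi\le1$ and $\chi=1$ near $E_N$. For large $k$, $L_kf$ vanishes on the support of $\chi$. By (2.4), for every $v$,
$$
|(L_kf,v)_{m_k}|=|\mathcal E_k(f,(1-\chi)v)|\le C_\chi\|v\|_{L^1(m_k)}+Cm_k(E_N^c)^{1/2}\mathcal E_k(v,v)^{1/2}.
$$
By the Hahn–Banach theorem, $L_kf=b_1+b_2$, where $|b_1|\le C_\chi$ and $|(b_2,v)_{m_k}|$ is bounded by the last term above. The time integral of $b_1$ is uniformly Lipschitz.

For $b_2$ we use the following inequality [14, Lemma 2.4]. If a stationary Markov chain has law $\pi$ and generator $L$, and $(b,v)_\pi^2\le A\,(-Lv,v)_\pi$ for all $v$, then
$$
\mathbb E\sup_{t\le T}\Big(\int_0^tb(X_s)\,ds\Big)^2\le24\,TA .
$$
For $b_2$ the right side is at most $CTm_k(E_N^c)$, which is uniformly small for large $N$. So the stationary walks are tight, with continuous limits.

*Step* 6. Start $X^k$ from the normalized restriction of $m_k$ to $B(x,\varepsilon)$. This law has bounded density with respect to $m_k$, so Steps 4 and 5 give convergence in path space.

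By the local central limit theorem, for large $k$ we can couple this walk with the walk started at $x_k$ as follows. With probability $1-O(\sqrt\varepsilon)$, both stay in $B(x,\varepsilon^{1/4})$ until time $\varepsilon$ and agree afterwards. Letting $\varepsilon\to0$ shows that the walks started at $x_k$ converge. For bounded $f$, the function $P_tf$ solves the heat equation and so is continuous in $D$. This identifies the limit as ORBM started at $x$. ∎

**Remark 3.2.** In the disc, the functions $H(r\,\cdot)$ with $r<1$ define classical reflected Brownian motions. Step 4, with $v_k=v$, shows that their semigroups converge to $P_t$ as $r\uparrow1$. ORBM in the disc is obtained as such a limit in [5, Theorem 3.5]. Since (1.1) is conformally invariant, ORBM in $D$ is a time-changed conformal image of ORBM in the disc, as in [5].

**Remark 3.3.** Different angles give different processes. The symmetric part of $\mathcal E$ determines $h$, and hence $\mu$ up to a constant, which is found by taking $u+iv=\phi$.

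The time change cannot always be avoided. In a circular sector about the positive axis with vertex $0$ and opening less than $\pi/2$, the function $H=cz^{-2}$ is allowed and $h$ is not integrable. This $H$ occurs as a limit, by Theorem 5.1.

## 4. The angle of reflection

We return to a single lattice domain $U$ with admissible rates. The angle $\theta$ was defined through the stationary measure, which depends on all the rates. We now show that it can be computed locally.

The *restriction* of $q$ to a lattice domain $U'\subset U$ keeps the jumps between vertices at graph distance at most $K$ in $U'$. It is admissible. For a cell $Q_x$ of $U$ and an integer $\ell\ge2$, let $U^\ell$ be the component of
$$
U\cap\big(x+(-\ell,\ell)e_1+(-\ell,\ell)e_2\big)
$$
that contains the interior of $Q_x$. It is a lattice domain, being a component of the intersection of two Jordan domains. Let $\theta^\ell(x)$ be the angle at $x$ for the restriction of $q$ to $U^\ell$.

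Let $W$ be planar Brownian motion and $\tau_r=\inf\{t:d(W_t)\le r\}$.

**Theorem 4.1.** *There is $\lambda>0$ such that for all lattice domains, all admissible rates and all $r\ge1$,*
$$
|\theta(z)-\theta^\ell(z)|\le C_r\ell^{-\lambda}\qquad\text{if }d(z)\le r, \tag{4.1}
$$
$$
|\theta(z)-\mathbb E_z\theta^\ell(W_{\tau_r})|\le\varepsilon(r,\ell):=C/r+C_r\ell^{-\lambda}\qquad\text{if }d(z)\ge r. \tag{4.2}
$$

We first estimate the effect of a change made behind one distant cross-cut. Let $\zeta$ map $U$ conformally onto the strip $\{|\operatorname{Im}\zeta|<\pi/2\}$. Suppose that $\operatorname{Re}\zeta\le0$ at the center of some cell and $\operatorname{Re}\zeta\ge T$ at the center of another. Put $\xi=(\operatorname{Re}\zeta\vee0)\wedge T$. This function is continuous on $\overline U$.

**Lemma 4.2.** *The oscillation of $\xi$ on each cell is at most $C$. There is a constant $a\in(0,1]$ such that, if $h'>0$ satisfies* (2.1) *at all vertices with $\xi<T$, then $u=h'/h$ satisfies*
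$$
|u(x)/u(y)-1|\le Ce^{-a(T-n)}\qquad\text{whenever }\xi(x),\xi(y)\le n\le T-C .
$$

*Proof.* *Step* 1. Any two cell centers are joined by a path in $\{d\ge c\}$. For $0<t<T$, the cross-cut $\{\xi=t\}$ separates two centers, so its diameter is at least $c$.

Suppose that $\xi$ takes all values in $(t_1,t_2)$ on a cell. The corresponding level curves then have length at least $c$ in a fixed neighborhood of that cell. So their modulus, which equals $(t_2-t_1)/\pi$, is at most $C$.

*Step* 2. Stop the two rays $\zeta^{-1}(t\pm i[0,\pi/2))$ as in Lemma 2.3. At the end of the upper ray we have $d\le R$, and the upper side of the strip has harmonic measure at least $1/2$. By Beurling's estimate, a path of diameter at most $C$ joins that point to the upper side. The same holds for the lower ray. Adding these two paths, chosen measurably in $t$, gives a path $\Gamma_t$ from one side to the other.

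Let $\Sigma_t$ be the set $N_M$ of the two stopped rays, with $M$ so large that $\Sigma_t\supset N_K(\Gamma_t)$. It is a connected set of vertices. By Step 1, there is a constant $M'$ such that $|\xi-t|<M'$ on $\Gamma_t\cup\Sigma_t$ for $0\le t\le T$.

For $M'\le t\le T-M'$, the path $\Gamma_t$ separates $\{\xi\le t-M'\}$ from $\{\xi\ge t+M'\}$. Let $A_t$ be the set of vertices in the component of $\overline U\setminus\Gamma_t$ that contains the first of these sets. Every jump between $A_t$ and its complement has both ends in $\Sigma_t$.

*Step* 3. Let $\widehat L$ be the generator of the reversed walk, whose rates are $\widehat q(x,y)=h(y)q(y,x)/h(x)$. We claim that the following holds for a large constant $N$. If $n\geq0$, $n+N<T$, and $u$ is positive and $\widehat L$-harmonic on $\{\xi\le n+N\}$, then
$$
\max_{\xi\le n}u\le C\min_{\xi\le n}u. \tag{4.3}
$$

Put $o=\zeta^{-1}(n)$ and $I=[n+M',n+M'+1]$, and let
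$$
\eta=\int_I\mathbf 1_{A_{t+2M'+1}}\,dt .
$$
Then $\eta=1$ on $\Sigma_t$ for $t\in I$, and $\eta=0$ where $\xi\ge n+4M'+2$. An edge along which $\mathbf 1_{A_t}$ changes must meet $\Gamma_t$. So Lemma 2.3 and (2.3) give
$$
\sum h[\eta]^2\le Ch(o).
$$

Let $w=\log u$ on $\{\xi\le n+N\}$, extended arbitrarily. Let $b(x)$ be the largest absolute increment of $w$ along an edge at $x$. If $N$ is large, positivity and harmonicity give $b\le C$ within graph distance $3K$ of the support of $\eta$. On that support,
$$
-\widehat Lw(x)=\sum_y\widehat q(x,y)\big(e^{w(y)-w(x)}-1-(w(y)-w(x))\big)\ge c\,b(x)^2 .
$$
For each $x$, choose a vertex $y$ within graph distance $K$ with $[w](x)\le b(y)$. Note that $[\eta^2](x)\le C[\eta](x)\big(\eta(y)+[\eta](x)\big)$. By (2.4),
$$
c\sum h\eta^2b^2\le\mathcal E(\eta^2,w)\le C\Big(\sum h[\eta]^2\Big)^{1/2}\Big(\sum h\eta^2b^2\Big)^{1/2}+C\sum h[\eta]^2 .
$$
Hence $\sum h\eta^2b^2\le Ch(o)$. With $\kappa(x)=|\{t\in I:x\in\Sigma_t\}|$, a second use of Lemma 2.3 gives
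$$
\int_I\sum_{x\in\Sigma_t}b(x)\,dt=\sum\kappa b\le\Big(\sum\frac{\kappa^2}h\Big)^{1/2}\Big(\sum h\eta^2b^2\Big)^{1/2}\le C .
$$
So $w$ has bounded oscillation on $\Sigma_t$ for some $t\in I$. The set $A_t$ contains all vertices with $\xi\le n$, and the reversed walk lands in $\Sigma_t$ when it leaves $A_t$. Optional stopping proves (4.3).

*Step* 4. The function $u=h'/h$ is $\widehat L$-harmonic on $\{\xi<T\}$. Apply (4.3) to $u-\min u$ and $\max u-u$, with extrema taken over $\{\xi\le n+N\}$ and an arbitrarily small positive constant added. This gives
$$
\operatorname*{osc}_{\xi\le n}u\le(1-c)\operatorname*{osc}_{\xi\le n+N}u .
$$
Iterating, and applying (4.3) to $u$ at the level $T-2N$, proves the lemma. ∎

*Proof of Theorem* 4.1. *Step* 1. Let $z$ lie in the cell $Q_x$ with $d(z)\le r$, and let $o$ be the center of that cell. We may assume that $\ell$ is large in terms of $r$. The domain $U^\ell$ is obtained from $U$ by removing the parts behind finitely many cross-cuts. There may be many of these, so we collect them into groups.

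Map $U$ onto $\mathbb D$ with $o\mapsto0$, and let $A$ be the closure of the image of the cross-cuts. By Koebe's theorem, the preimage of $\{|w|\le1/2\}$ lies in $B(o,Cr)$. The cross-cuts lie outside $B(o,c\ell)$. Take the logarithmic cutoff function between these two circles, transfer it to $\mathbb D$, and extend it by reflection in $\partial\mathbb D$. The result equals one on $A$, vanishes for $|w|\ge2$, and has Dirichlet integral at most $4\pi/\log(c\ell/r)$. Hence the logarithmic capacity of $A$ is at most $C(r/\ell)^{1/2}$.

By Frostman's lemma, the $a$-dimensional Hausdorff content of a compact set is at most $C$ times the $a$th power of its capacity. So $A$ is covered by finitely many discs whose radii satisfy $\sum r_j^a\le C(r/\ell)^{a/2}$.

Each component of their union that meets $A$ contains a whole cross-cut, so it reaches $\partial\mathbb D$. Enclose its part in $\overline{\mathbb D}$ in a hyperbolic half-plane of comparable diameter. Whenever two half-planes meet, replace them by the half-plane over the union of their boundary arcs. Since $a\le1$, we end with disjoint closed half-planes $B_1,\dots,B_n$ that cover $A$ and whose boundary arcs have lengths $l_j$ with
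$$
\sum_j l_j^a\le C(r/\ell)^{a/2}. \tag{4.4}
$$
Each removed part of $U$ lies in one $B_j$.

*Step* 2. Let $U_{(j)}$ be obtained from $U$ by removing the parts that lie in $B_1,\dots,B_j$. Let $h_{(j)}$ be the stationary measure for the restricted rates, with $h_{(j)}(x)=1$. Thus $U_{(0)}=U$ and $U_{(n)}=U^\ell$.

The geodesic bounding $B_j$ is a cross-cut of $U_{(j-1)}$. Brownian motion from $o$ hits it before leaving $U_{(j-1)}$ with probability at most $Cl_j$. A cross-cut of the disc that is hit from $0$ with probability $\omega$ has diameter at most $C\omega$. Hence $U_{(j-1)}$ has a strip coordinate $\zeta$, with $\zeta(o)=0$, in which the parts removed at stage $j$ lie in $\{\operatorname{Re}\zeta\ge T\}$ and $e^{-T}\le Cl_j$.

By the first assertion of Lemma 4.2, $h_{(j)}$ satisfies equation (2.1) for $U_{(j-1)}$ wherever $\xi<T-C$. By the second assertion, $h_{(j)}/h_{(j-1)}=1+O_r(l_j^a)$ within graph distance $Cr$ of $x$. Multiplying over $j$ and using (4.4), we get $h_{(n)}/h_{(0)}=1+O_r(\ell^{-a/2})$ there.

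In both $U$ and $U^\ell$, the number $\mu(x)$ is the same linear combination of these values of the stationary measure. It is obtained by summing $2J$ along a chain of cells from $Q_x$ to the nearby boundary. This proves (4.1) with $\lambda=a/2$.

*Step* 3. It remains to show that $|\theta(z)-\mathbb E_z\theta(W_{\tau_r})|\le C/r$, and we may assume that $r$ is large. Let $T_0=0$, and let $T_{n+1}$ be the first exit time after $T_n$ from the disc with center $W_{T_n}$ and radius $d(W_{T_n})/2$. On $\{T_n<\tau_r\}$, Lemma 2.2(i) shows that $\theta$ is within $C/d(W_{T_n})$ of a harmonic function on that disc. Therefore
$$
|\theta(z)-\mathbb E_z\theta(W_{\tau_r})|\le C\,\mathbb E_z\sum_{T_n<\tau_r}\frac1{d(W_{T_n})}\le C\,\mathbb E_z\int_0^{\tau_0}\frac{\mathbf 1\{d(W_t)\ge r/2\}}{d(W_t)^3}\,dt .
$$
Since $U$ is simply connected, Brownian motion started in $\{d\le y\}$ leaves $U$ within time $y^2$ with probability at least $c$. So the expected time spent in $\{d\le y\}$ before $\tau_0$ is at most $Cy^2$. Summing over $y=2^jr$ bounds the right side by $C/r$. ∎

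## 5. Prescribed angles and homogeneous boundary rules

We first prove the converse of Theorem 3.1(i).

**Theorem 5.1.** *For every bounded simply connected $D$ and every $\theta\in\Theta$, there are $K$ and admissible rates $q_k$ such that $\theta_k\to\theta$.*

*Proof.* Let $q^0$ be the restriction of the rates $p$ to a lattice domain, and let $J^0=\sum q^0(x,y)I_{xy}$. This flow is bounded. It vanishes where $d\ge C$, because $\sum_zj_\nu(z)=0$.

For $|\beta|<\pi/2$, let $J_\beta$ be the counterclockwise flow of size $\frac12\tan\beta$ along the boundary. Define $q_\beta$ by adding $(J_\beta-J^0)^+(x,y)$ to $q^0(x,y)$ for neighbors $x,y$. These rates are admissible for a larger $K$, and $\sum q_\beta(x,y)I_{xy}=J_\beta$. Since $J_\beta$ has no divergence, $h\equiv1$ is stationary, and the angle is identically $\beta$.

Suppose next that $\theta\circ\phi^{-1}$ is the Poisson integral of a step function. At each vertex $x$ use the rates $q_\beta(x,\cdot)$, where $\beta$ is the value of the step function at $\arg\phi_k(x)$.

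Fix $r$ and $\ell$. By Beurling's estimate, the box domain $U^\ell$ around $W_{\tau_r}$ has image of diameter $O(\delta_k^{1/2})$ under $\phi_k$. The law of $\phi_k(W_{\tau_r})$ converges to harmonic measure on the circle. So, with probability tending to one, a single value $\beta$ is used in the box. In that case $|\theta_k^\ell(W_{\tau_r})-\beta|\le C_r\ell^{-\lambda}$, by (4.1) applied to $q_\beta$. Now (4.2) gives $\theta_k\to\theta$.

A general $\theta$ is a locally uniform limit of such Poisson integrals with the same bound, and hence with the same $K$. A diagonal argument completes the proof. ∎

Let $\{\omega_x\}_{x\in\Lambda}$ be i.i.d. labels. A *homogeneous rule* defines $q(x,x+\cdot)$ as a fixed measurable function of two things: the label $\omega_x$, and the positions relative to $x$ of the cells of $U$ that have a corner within graph distance $K$ of $x$. We require the resulting rates to be admissible always.

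Deterministic rules are included. Examples are $q_\beta$ and the rule $q^0$, which suppresses the jumps of $p$ that do not fit in the domain. The labels used for different $k$ may be coupled in any way. From now on $\delta_k\le1/k$, and distances are in lattice units unless stated otherwise.

Fix integers $r$ and $\ell$. Let $\bar\theta^\ell$ be the mean of $\theta^\ell$ over the labels, and put
$$
u(z)=\mathbb E_z\bar\theta^\ell(W_{\tau_r}).
$$
This function is deterministic, bounded, and harmonic on $\{d>r\}$. We write $u_k$ when $U=U_k$.

**Lemma 5.2.** *For every homogeneous rule, every $D$ and every $\eta>0$, almost surely*
$$
\limsup_{k\to\infty}\ \sup\big\{|\theta_k(\delta_kz)-u_k(z)|:z\in U_k,\ d(z)\ge\delta_k^{-\eta}\big\}\le\varepsilon(r,\ell).
$$

*Proof.* The quantity $\mathbb E_z\theta^\ell(W_{\tau_r})$ is a weighted average of the bounded variables $\theta^\ell(x)$. By Beurling's estimate, the weights are at most $C_rd(z)^{-1/2}$. The variables split into $C\ell^2$ families, each consisting of independent variables. By Hoeffding's inequality, a fixed deviation from the mean has probability at most $C\exp(-c\,d(z)^{1/2})$, with constants independent of $k$ and $z$.

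Sum this over the $O(\delta_k^{-2})$ relevant cell centers, and use the Borel–Cantelli lemma and (4.2). The passage from centers to other points costs $O(1/d)$. ∎

Call a unit vector *irrational* if it is orthogonal to no nonzero vector of $\Lambda$. After all but countably many rotations, a given rectifiable curve has irrational normal at almost every point.

**Theorem 5.3.** *For every homogeneous rule there is a deterministic Borel function $\vartheta$ of irrational directions, with $|\vartheta|\le\theta_0$, that has the following property. Let $\partial D$ be a rectifiable Jordan curve whose inward normal $\mathbf n$ is irrational almost everywhere. Then, almost surely, $\theta_k$ converges to the harmonic extension $\theta$ of $\vartheta(\mathbf n)$. If $\partial D$ is also $C^1$, the walks with $g_k=1$ converge to ORBM with angle $\theta$, in the sense of Theorem* 3.1(iii).

**Theorem 5.4.** *Let $e_2=e^{i\pi/3}e_1$, let $D$ be the von Koch snowflake built on the triangle with vertices $0,e_1,e_2$, and let $\delta_k=3^{-k}$. For every homogeneous rule there is a deterministic $\beta\in(-\pi/2,\pi/2)$ such that, almost surely, the walks with $g_k=1$ converge to ORBM with constant angle $\beta$, in the sense of Theorem* 3.1(iii).

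Both proofs use the following three observations.

*Comparison.* Let $\Omega$ be a bounded simply connected domain or a half-plane. Define $u_\Omega(z)$ as above, from the cells of $\Lambda$ that are good for $\Omega$ and connected to $z$. The stopping rule and $\bar\theta^\ell$ depend only on which cells within some distance $L=L(r,\ell)$ are good. Hence
$$
|u_\Omega(z)-u_{\Omega'}(z)|\le\pi\,\mathbb P_z(W\text{ comes within distance }L\text{ of }S\text{ by time }\tau_r), \tag{5.1}
$$
where $S$ is the union of the cells that are good for exactly one of $\Omega$ and $\Omega'$. Also, $u_\Omega(z)$ is unchanged when $\Omega$ and $z$ are translated by the same lattice vector.

*Dependence on $r$ and $\ell$.* By (4.2), the functions $u$ for two pairs $(r,\ell)$ and $(r',\ell')$ differ by at most $\varepsilon(r,\ell)+\varepsilon(r',\ell')$ on $\{d\ge r\vee r'\}$. This extends to half-planes by (5.1). So any limits of $u$ found below converge as $\varepsilon(r,\ell)\to0$.

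*John property.* Suppose that $D$ is a quasidisc, as $C^1$ Jordan domains and the snowflake are. Then any two points $z,w$ of $D^c$ are joined in $D^c$ by a curve of diameter at most $C|z-w|$. The complements of the $U_k$ have the same property, uniformly in $k$. It is enough to check this for boundary points. Very close ones are joined along $\partial U_k$. Otherwise we use that each lies on a cell outside $U_k$ that meets $\delta_k^{-1}D^c$.

This property of the complement implies the John condition, quantitatively [17, Section 4]. Thus every cell center $z$ is joined to $x_0/\delta_k$ in $U_k$ by a curve of length at most $C/\delta_k$ on which
$$
d\ge c\,(s+d(z))\quad\text{at arclength } s\text{ from }z. \tag{5.2}
$$

*Proof of Theorem* 5.3. *Step* 1. Fix an irrational $\mathbf n$ and let $\Pi_b=\{w:w\cdot\mathbf n>b\}$. Let $z$ have height $y=z\cdot\mathbf n-b$. Suppose that $\Pi_{b+\varepsilon}\subset\Omega\subset\Pi_{b-\varepsilon}$ inside $B(z,2y/\sqrt\varepsilon)$.

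By uniform equidistribution of irrational rotations, for large $y$ the set $S$ for $\Omega$ and $\Pi_b$ has at most $Cy\sqrt\varepsilon$ cells in this ball. Before leaving $\Pi_b$, Brownian motion comes within distance $L$ of a given one of them with probability at most $C_L/y$. It leaves $B(z,y/\sqrt\varepsilon)$ first with probability at most $C\sqrt\varepsilon$. So (5.1) gives
$$
|u_\Omega(z)-u_{\Pi_b}(z)|\le C_L\sqrt\varepsilon\qquad\text{for }y\ge y_0(\varepsilon,\mathbf n,L). \tag{5.3}
$$

Let $z'$ have the same height $y$ in $\Pi_{b'}$. The set $\Lambda\cdot\mathbf n$ is dense in $\mathbb R$. So a lattice translation of $(\Pi_{b'},z')$ makes $|b-b'|\le\varepsilon$ and $|z-z'|\le C_{\varepsilon,\mathbf n}$. By (5.3) and the gradient estimate for harmonic functions, $u_{\Pi_b}(z)-u_{\Pi_{b'}}(z')\to0$ uniformly as $y\to\infty$.

By the strong Markov property, the supremum of these values at height $y$ is nonincreasing in $y$, and their infimum is nondecreasing. So they have a common limit $\vartheta_{r,\ell}(\mathbf n)$. Let $\vartheta$ be the limit of $\vartheta_{r,\ell}$ as $\varepsilon(r,\ell)\to0$.

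*Step* 2. In the original scale, run Brownian motion from $z\in D$. Let $Z$ be its exit point, and let $Z_k$ be its position when it first comes within $y\delta_k$ of $\partial D$. For large $y$ and $k$, we have $u_k(z/\delta_k)=\mathbb E\,u_k(Z_k/\delta_k)$. By Beurling's estimate, $|Z_k-Z|/(y\delta_k)$ is tight, uniformly in $k$ and $y$.

By the F. and M. Riesz theorem, $\partial D$ almost surely has a tangent at $Z$, with irrational normal. In a ball of radius $O(\delta_k)$ about $Z$, the domain lies between two translates of the tangent half-plane that are $o(\delta_k)$ apart. Apply (5.3), let $k\to\infty$, and then let $y\to\infty$. We obtain
$$
u_k(z/\delta_k)\to\mathbb E_z\vartheta_{r,\ell}(\mathbf n(Z)).
$$
Lemma 5.2 and Theorem 3.1(i) now give the first assertion.

*Step* 3. Let $\partial D$ be $C^1$. We must check that the stationary distributions are tight. By (5.2), every cell center is within bounded hyperbolic distance of a point with $d\ge R'$, where $R'$ is any fixed large number. If that point is near $\partial D$ in the original scale, it lies on the inward normal at a nearest boundary point.

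Given $\varepsilon>0$, every point of $\partial D$ is the vertex of a circular sector in $D$ that is symmetric about the normal and has opening $\pi-\varepsilon$ and a fixed radius. Comparison with this sector bounds the hyperbolic density of $D_k$ on the normal. At distance $s\in[R'\delta_k,c_\varepsilon]$ from $\partial D$ it is at most $(1+C\varepsilon)/s$, if $R'$ is large.

By Lemma 2.2(ii) and (2.3),
$$
h_k\le C\operatorname{dist}(\cdot,\partial D)^{-\alpha(1+C\varepsilon)}.
$$
For small $\varepsilon$ the right side is integrable on $D$. So Theorem 3.1(iii) applies. ∎

*Proof of Theorem* 5.4. *Step* 1. The following argument plays the role of the mixing properties of harmonic measure on self-similar sets, which go back to Carleson [6]. Let $u^+(y)$ and $u^-(y)$ be the supremum and infimum of $u_k(z)$ over all $k$ and all $z$ with $d(z)=y\ge r$. By the strong Markov property, $u^-(y)\le u_k\le u^+(y)$ on $\{d\ge y\}$. So $u^\pm$ are monotone, with limits $u^\pm(\infty)$. We show that these limits are equal.

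Choose $z\in U_k$ and $z'\in U_{k'}$, both with $d=y$, at which $u^+(y)$ and $u^-(y)$ are attained up to $1/y$. Every Koch arc in the construction contains arcs of all six orientations three generations later. So within distance $Cy$ of $z$ and of $z'$ there are Koch arcs of $3^k\partial D$ and $3^{k'}\partial D$ with the same orientation and the same size, comparable to $y$. Their endpoints lie in $\Lambda$, so they are lattice translates of each other. After this translation, the two snowflakes coincide in a disc of radius $cy$ about the middle of the arc.

Fix a large $N$. Choose corresponding points $w$ and $w'$ of the two domains, whose distances to the middle of the arc and to the boundary are both comparable to $y/N$. By (5.1) and Beurling's estimate, $|u_k(w)-u_{k'}(w')|\le CN^{-1/2}$ for large $y$.

The snowflake is a uniform domain, so $z$ and $w$ are joined in $\{d\ge2c_Ny\}$ by a curve of length at most $Cy$. Harnack's inequality gives
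$$
0\le u^+(c_Ny)-u_k(w)\le C_N\big(u^+(c_Ny)-u_k(z)\big).
$$
The right side tends to zero as $y\to\infty$. Thus $u_k(w)\to u^+(\infty)$, and similarly $u_{k'}(w')\to u^-(\infty)$. Since $N$ is arbitrary, the two limits agree.

Let $\beta$ be the limit of their common value as $\varepsilon(r,\ell)\to0$. By Lemma 5.2, almost surely, for every $\eta>0$,
$$
\sup\big\{|\theta_k(\delta_kz)-\beta|:d(z)\ge\delta_k^{-\eta}\big\}\to0. \tag{5.4}
$$

*Step* 2. Fix $\eta\in(0,1/2)$ and let $k$ be large. By (5.4), Lemma 2.2(ii) applies with exponent $\eta$ on $\{d\ge C_\eta\delta_k^{-\eta}\}$.

Follow the curve (5.2) from a cell center $z$. Its hyperbolic length is at most $C+C\log^+(1/(\delta_kd(z)))$. It lies in the above set except for an initial part of hyperbolic length at most $C_\eta+C\eta\log(1/\delta_k)$. That part is present only if $d(z)\le C_\eta\delta_k^{-\eta}$, and on it we use (2.3). We obtain
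$$
h_k(\delta_kz)\le C_\eta\,(\delta_kd(z))^{-C\eta},
$$
where the constant in the exponent does not depend on $\eta$.

For small $\eta$ this gives $h_k\le C\operatorname{dist}(\cdot,\partial D)^{-1/2}$. The right side is integrable, because $\partial D$ has Minkowski dimension $\log4/\log3<3/2$. So the stationary distributions are tight, and Theorem 3.1(iii) applies. ∎

**Remark 5.5.** A constant angle means that $h\equiv1$. So in the snowflake the stationary distribution of the walk converges to the uniform distribution, for every homogeneous rule. If $p$ and the law of the rule are invariant under the reflection that exchanges $e_1$ and $e_2$, then $\beta=-\beta$. The limit is then normally reflected Brownian motion, although the walks need not be reversible.
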